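# The ACC for minimal log discrepancies of threefolds and of hyperquotient singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shokurov's ACC conjecture for minimal log discrepancies in dimension three. In every dimension, we prove it for smooth varieties and for finite quotients of klt local complete intersections. In both settings we bound the log discrepancy of some divisor computing the minimal log discrepancy. In particular, the Mustață–Nakamura conjecture holds on smooth varieties of every dimension.

## 1. Introduction

Varieties are quasi-projective over $\mathbb C$, and we follow [KM]. We write $a(E,X,B)$ for the log discrepancy. For an lc pair $(X,B)$ and a non-generic point $\eta\in X$, the minimal log discrepancy $\operatorname{mld}_\eta(X,B)$ is the minimum of $a(E,X,B)$ over the divisors $E$ with centre $\overline{\{\eta\}}$.

Shokurov conjectured that these numbers satisfy the ascending chain condition (ACC) when $\dim X$ is fixed and the coefficients of $B$ lie in a set satisfying the descending chain condition (DCC). Together with lower semicontinuity, this implies termination of flips [Sh]. A proof of lower semicontinuity has recently been announced [LSC].

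### Previous results

The ACC is known for surfaces (Alexeev [Al] and Shokurov), toric pairs [Bo, Am2], exceptional singularities [HLS], and quotient singularities without boundary [NS1]. For *finite* coefficient sets it is known on a fixed germ [K14], and for fixed Gorenstein index with Cartier boundary components [Na].

For threefolds, the best previous results cover:

- sequences of mlds with limit at least $1$ (Han–Liu–Luo [HLL]);
- sequences with limit greater than $5/6$ when $B=0$ (Liu–Luo [LL], after Jiang [Ji]);
- smooth threefolds, and then a fixed threefold (Kawakita [K23, K24]);
- bounded families of threefolds (Chen–Lin [CL]).

On a fixed klt germ, the ACC is equivalent to the Mustață–Nakamura conjecture, which says that the mld is computed by a divisor $E$ with $a(E,X,0)$ bounded [MN, K21]. Han and Luo conjectured that the bound is independent of the germ, and proved this for surfaces [HL]. To my knowledge, the ACC was open for general threefolds, and for smooth varieties in every dimension at least four.

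### New results

Fix a DCC set $I\subset(0,1]$. Enlarging it, we assume $1\in I$.

**Theorem A.** *Consider all lc pairs $(X,B)$ of dimension three with coefficients in $I$, and all non-generic points $\eta\in X$.*

1. *The numbers $\operatorname{mld}_\eta(X,B)$ satisfy the ACC.*
2. *There is $\ell=\ell(I)$ such that, if $K_X$ is $\mathbb Q$-Cartier, some divisor $E$ computing $\operatorname{mld}_\eta(X,B)$ has $a(E,X,0)\le\ell$.*

Let $Y$ be a klt local complete intersection (lci) variety with a faithful action of a finite group $G$. Let $\Delta=\sum b_jD_j$, where $b_j\in I$, the $D_j$ are $G$-invariant effective Cartier divisors, and $(Y,\Delta)$ is lc. The $D_j$ need not be reduced and may share components. Let $\pi:Y\to X=Y/G$ be the quotient, and define $B_s$ by
$$\pi^*(K_X+B_s)=K_Y+(1-s)\Delta\qquad(0\le s\le1).$$
We call $(X,B):=(X,B_0)$ an *$I$-hyperquotient pair*. The divisor $B_1$ is the branch divisor, and it is zero if $G$ acts freely in codimension one.

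**Theorem B.** *Consider all $I$-hyperquotient pairs $(X,B)$ of a fixed dimension $d$, with no bound on $|G|$, and all non-generic points $\eta\in X$.*

1. *The numbers $\operatorname{mld}_\eta(X,B)$ satisfy the ACC.*
2. *There is $\ell=\ell(d,I)$ such that some divisor $E$ computing $\operatorname{mld}_\eta(X,B)$ has $a(E,X,B_1)\le\ell$.*

**Corollary C.** *Let $x\in X$ be a germ of any dimension, with maximal ideal $\mathfrak m$. Suppose that $X$ is smooth or, more generally, the quotient of a klt lci variety by a finite group acting freely in codimension one. Consider $\mathbb R$-ideals $\mathfrak a=\prod\mathfrak a_j^{r_j}$ on $X$.*

1. *For exponents in a DCC set, the numbers $\operatorname{mld}_x(X,\mathfrak a)$ satisfy the ACC. So do the $a$-lc thresholds, for each $a\ge0$.*
2. *For exponents in a finite set, $\operatorname{mld}_x(X,\mathfrak a)$ is computed by a divisor $E$ with $a(E,X,0)$ bounded.*
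3. *For exponents in a finite set, there is $l$ such that $\operatorname{mld}_x(X,\mathfrak a)$ depends only on the $r_j$ and the ideals $\mathfrak a_j+\mathfrak m^l$.*

The bounds are not effective. We do not prove the ACC for arbitrary singularities of dimension at least four.

### Method

That a divisor computing the mld should have bounded complexity is suggested by the work of Liu and Xie [LX] for surfaces, which builds on [K17]. They pass to the minimal resolution, where the boundary stays effective. They then show that, for a plt pair, the further blow-ups leading to a divisor computing the mld form a chain. So that divisor is monomial for a very simple structure, however complicated $B$ is.

Their conclusion, that a Kollár component computes the mld, fails for threefolds [LX, Example 6.1]. However, both steps have loose analogues here.

- The minimal resolution corresponds to a terminal model of an abelian cover (§6). Such reductions to hyperquotients go back to Reid and are used in [Ji].
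- The chain corresponds to a *finite list of toroidal models*. After freezing some coordinates of the relevant family of arcs, only a Taylor polynomial of bounded degree matters. We toroidalize the universal polynomial of that degree and then reduce the large monomial weights (§§2–3).

The use of jets and their semicontinuity comes from [EMY], and a degeneration argument also appears in [K23]. Toroidalization as a source of uniformity over valued fields comes from [De]. Twisted arcs come from [DL, NS1]. To handle unbounded groups in §4, we combine a degeneration with the closed-subgroup argument from the toric case [La, Bo, Am2].

## 2. Contact loci over $k[[t]]$

In §§2–3, $k$ is any algebraically closed field containing $\mathbb C$, and $\operatorname{ord}$ is the $t$-adic order. We let $0\in\mathbb N$. For a vector $m$, we write $|m|$ for the sum of its entries and $\max m$ for the largest entry. Inequalities between vectors are entrywise.

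An *$r$-tuple in $n$ variables* is an element $F\in(k[y_1,\dots,y_n][[t]])^r$. Regard $J_l=(k[t]/t^l)^n$ as an affine space of dimension $nl$. For $m\in\mathbb N^r$ and $l>\max m$, put
$$Z_l(F,m)=\{y\in J_l: F_j(y)\equiv0 \bmod t^{m_j}\text{ for all }j\},\qquad c_F(m)=\operatorname{codim}Z_l(F,m).$$
The empty set has codimension $\infty$.

The number $c_F(m)$ is independent of $l$, is nondecreasing in $m$, and depends only on $F\bmod t^{\max m}$. It is unchanged by extending $k$ or translating $y$ by an element of $k[[t]]^n$. If it is finite, it is at most $|m|$, the number of equations.

A derivation $\partial$ of a field $L$ acts on $L[[t]]$ coefficientwise, and $\operatorname{ord}\partial u\ge\operatorname{ord}u$. This has the following consequence.

**(Log)** Let $E$ be an snc divisor on a smooth variety $W$, and let $\xi:\operatorname{Spec}L[[t]]\to W$ be an arc not contained in $E$. For each $\mathbb C$-derivation $\partial$ of $L$, the derivation $\partial\circ\xi^*$ defines a linear map $\xi^*\Omega^1_W(\log E)\to L[[t]]$.

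**Lemma 2.1.**

(a) *Let $\varphi\in k[[t,z_1,\dots,z_n]]^n$ satisfy $t^{m_j}\mid F_j(\varphi)$ for all $j$. Suppose that $\det(\partial\varphi/\partial z)|_{z=0}$ has order $c<\infty$. Then $Z_l(F,m)$ has dimension at least $nl-c$ at the jet $\varphi(t,0)$.*

(b) *Let $C\subset J_l$ be irreducible and closed, of codimension $c$. There are an algebraically closed field $L\supset k$, an arc $y\in L[[t]]^n$ lying over the generic point of $C$, and $k$-derivations $\partial_1,\dots,\partial_n$ of $L$ such that $\operatorname{ord}\det(\partial_iy_h)\le c$.*

*Proof.* (a) Substituting $z_h=\sum_{i<l}z_{hi}t^i$ gives a morphism $\operatorname{Spec}k[[z_{hi}]]\to Z_l(F,m)\subset J_l$. Its differential at the closed point is multiplication by $(\partial\varphi/\partial z)|_{z=0}$ on $(k[t]/t^l)^n$, which has rank at least $nl-c$. Restrict to a linear subspace complementary to the kernel. This gives a surjection from the completed local ring of $Z_l(F,m)$ onto a power series ring in at least $nl-c$ variables.

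(b) Extend the generic point of $C$ to an arc $y$ by taking independent indeterminates as all further coefficients. Let $L$ be an algebraic closure of the field generated by the coefficients. Let $\Lambda\subset L[[t]]^n$ be the submodule generated by the vectors $\partial y$, for $\partial\in\operatorname{Der}_k(L)$.

For $l'\ge l$, the coefficients of $y\bmod t^{l'}$ generate a field of transcendence degree $nl'-c$. As the characteristic is zero, the vectors $\partial y\bmod t^{l'}$ span an $L$-space of that dimension. Hence $\Lambda$ has colength at most $c$. By Nakayama's lemma, we can choose a basis of $\Lambda$ among the generators $\partial y$. ∎

The next lemma freezes the coordinates one at a time without losing codimension.

**Lemma 2.2 (slicing).** *Suppose $c_F(m)<\infty$, and fix $l>\max m$. There are integers $0\le s_1\le\dots\le s_n<l$ with sum $c_F(m)$ and the following property. For $0\le p<n$, put $\sigma_p=s_1+\dots+s_p$. Then there is an $r$-tuple $F^{(p)}$ in $n-p$ variables, over an algebraically closed extension of $k$, such that:*

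1. *$c_F(m')\le\sigma_p+c_{F^{(p)}}(m')$ for **every** $m'\in\mathbb N^r$;*
2. *$Z_l(F^{(p)},m)$ contains an irreducible closed subset, of codimension $c_F(m)-\sigma_p$ in the jet space, on which all coordinates have order at least $s_{p+1}$.*

*Proof.* Let $C$ be a component of $Z_l(F,m)$ of maximal dimension. It is not a point, because $l>\max m$. Let $s<l$ be maximal such that $y\bmod t^s$ is constant on $C$. After translating and renumbering, all coordinates have order at least $s$ on $C$, and the coefficient of $t^s$ in $y_1$ is nonconstant on $C$.

We claim that $y_1:C\to t^sk[t]/t^l$ is dominant. Choose a smooth point $y^0\in C$, lying on no other component, at which that coefficient has nonzero differential. There is a formal curve $\varphi(z)\in((k[t]/t^l)[[z]])^n$ in $C$ with $\varphi(0)=y^0$ and $\operatorname{ord}\varphi_1'(0)=s$.

The substitution $z\mapsto t^iz$ preserves the congruences $F_j(\varphi)\equiv0\bmod t^{m_j}$. So $\varphi(t^iz)$ is a formal curve in $Z_l(F,m)$ through $y^0$, and hence lies in $C$. Its tangent vector is $t^i\varphi'(0)$. The first coordinates of these vectors span $t^sk[t]/t^l$, which proves the claim.

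Let $u=\sum_{i\ge s}u_it^i$ with indeterminate coefficients. Put $F'=F(u,y_2,\dots,y_n)$, over an algebraic closure of $k(u_s,u_{s+1},\dots)$. For any $m'$ and large $l'$, the set $Z_{l'}(F',m')$ is a geometric generic fibre of
$$y_1:\ Z_{l'}(F,m')\cap\{\operatorname{ord}y_1\ge s\}\longrightarrow t^sk[t]/t^{l'}.$$
Therefore $c_F(m')\le s+c_{F'}(m')$.

By the claim, a component $C'$ of the geometric generic fibre of $C$ has codimension $c_F(m)-s$. The inequality for $m'=m$ shows that $C'$ is a component of $Z_l(F',m)$ of maximal dimension. All coordinates have order at least $s$ on $C'$.

Set $s_1=s$ and repeat with $(F',C')$. Let $F^{(p)}$ be the tuple reached after $p$ steps, translated as in the first paragraph. After $n$ steps the codimension is zero, so $\sum s_i=c_F(m)$. ∎

## 3. Bounded contact orders

A *linear model* is a pair of linear maps $\mu:\mathbb Z^q\to\mathbb Z^r$ and $\kappa:\mathbb Z^q\to\mathbb Z$ with nonnegative coefficients, for some $q\ge0$.

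**Proposition 3.1.** *Fix $r$ and positive integers $n,D$. There is a finite set of linear models with the following property.*

*Let $F$ be an $r$-tuple in $n$ variables over any $k$. Let $C\subset Z_l(F,m)$ be irreducible and closed, of codimension $c$ in $J_l$. Suppose that all coordinates have order at least $s$ on $C$, where $s<l$ and $Ds\ge\max m$. Then there are a model $(\mu,\kappa)$ in the set and $a\in\mathbb Z_{>0}^q$ such that:*

1. *$\mu(a)\ge m$ and $\kappa(a)\le c$.*
2. *Suppose that $a'\in\mathbb Z^q_{>0}$ agrees with $a$ outside a set $T$ of indices, and that $\max\mu(a')\le a_i$ for all $i\in T$. Then $c_F(\mu(a'))\le\kappa(a')$.*

*Proof.* **Step 1: the models.** We use weak toroidalization [ADK, Theorem 1.1]. Let $X_0\to S$ be a dominant morphism of varieties, and let $Z\subsetneq X_0$ be closed. The theorem gives projective birational morphisms $W\to X_0$ and $S'\to S$ from smooth varieties, snc divisors $E\subset W$ and $E'\subset S'$, and a compatible toroidal morphism $\tau:(W,E)\to(S',E')$. Moreover, $E$ contains the preimage of $Z$, and $W\setminus E\to X_0$ is an open embedding. Since $\tau$ is dominant and formally locally monomial, the sheaf
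$$\Omega=\Omega^1_W(\log E)/\tau^*\Omega^1_{S'}(\log E')$$
is locally free.

Let $S_0$ be the complex affine space of $r$-tuples of polynomials in $y_1,\dots,y_n$ of degree less than $D$. Let $\mathcal P$ be the universal tuple. For an irreducible closed subvariety $S\subset S_0$, consider the ideals
$$\mathfrak b_j=(\mathcal P_j)+(y_1,\dots,y_n)^D$$
on $S\times\mathbb A^n$. Let $X_0$ be the blow-up of their product, and let $Z$ be the preimage of $S\times\{0\}$. Apply weak toroidalization, and write $E=\sum E_i$. Then $U=W\setminus E$ is an open subset of $S\times\mathbb A^n$, and
$$\mathfrak b_j\mathcal O_W=\mathcal O_W\Big(-\sum_i\mu_{ji}E_i\Big),\qquad \mu_{ji}\ge0.$$
The sheaf $\Omega$ has rank $n$ and is generated on $U$ by $dy_1,\dots,dy_n$. So the section $dy_1\wedge\dots\wedge dy_n$ of $\det\Omega$ has divisor $\sum\kappa_iE_i$, with $\kappa_i\ge0$. Each set of components of $E$ now gives a linear model, namely $\mu(a)_j=\sum\mu_{ji}a_i$ and $\kappa(a)=\sum\kappa_ia_i$.

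Choose a dense open $S^\circ\subset S$ contained in the image of $U$, over which $S'\to S$ is an isomorphism. By Noetherian induction, finitely many such sets $S^\circ$ cover $S_0$. We take all the linear models arising from these finitely many $S$.

**Step 2: proof of (1).** Write $F=P+Q$, where $P\in S_0(k[[t]])$ and each $Q_j$ lies in $(y_1,\dots,y_n)^D$. The generic point of the arc $P$ lies in one of the sets $S^\circ$. Then $P$ is an arc in $S$, and it lifts uniquely to a $k[[t]]$-point of $S'$.

Apply Lemma 2.1(b) to $C$. Since $\det(\partial_iy_h)\ne0$, the series $y_1,\dots,y_n$ are algebraically independent over $k((t))$. Hence the generic point of the arc $(P,y)$ lies in $U$. By properness, this arc lifts to $\xi:\operatorname{Spec}L[[t]]\to W$.

Let $E_1,\dots,E_q$ be the components of $E$ through $\xi(0)$, and let $a_i$ be the order of $\xi$ along $E_i$. We have $\operatorname{ord}Q_j(y)\ge Ds\ge m_j$, so also $\operatorname{ord}P_j(y)\ge m_j$. Thus $\xi$ has order at least $m_j$ along $\mathfrak b_j$, which means $\mu(a)\ge m$.

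The arc $\tau\circ\xi$ is the lift of $P$, so it is defined over $k$. By (Log), each $\partial_i$ therefore defines a linear map $\xi^*\Omega\to L[[t]]$. Evaluating $dy_1\wedge\dots\wedge dy_n$ on these maps gives
$$\kappa(a)\le\operatorname{ord}\det(\partial_iy_h)\le c.$$

**Step 3: proof of (2).** Extend scalars to $L$. Put $w=\xi(0)$ and $m'=\mu(a')$, and fix $l'>\max m'$. Choose regular parameters $u_1,u_2,\dots$ at $w$ with $E_i=\{u_i=0\}$ for $i\le q$. For $\lambda\in L$, define an arc $\xi_\lambda$ through $w$ by
$$\xi_\lambda^*u_i=\lambda t^{a_i'}\quad(i\in T),\qquad \xi_\lambda^*u_i=\xi^*u_i\quad(i\notin T).$$
Let $(P^\lambda,y^\lambda)$ be its image in $S\times\mathbb A^n$. Modulo any power of $t$, this depends polynomially on $\lambda$. Put $F^\lambda=P^\lambda+Q$, with the same tail $Q$ as before.

Since $a_i\ge\max m'$ for $i\in T$, the arcs $\xi_0$ and $\xi$ agree modulo $t^{\max m'}$. Hence
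$$c_{F^0}(m')=c_F(m').\tag{3.1}$$

Now fix $\lambda\ne0$, so that $\xi_\lambda$ has order $a_i'$ along $E_i$ for each $i\le q$. Let $\theta_1,\dots,\theta_n$ be a basis of $\Omega^\vee$ at $w$. These are derivations of $\mathcal O_{W,w}$. They kill the functions pulled back from $S$ and preserve each ideal $\mathfrak b_j\mathcal O_{W,w}$. Consider the ring homomorphism
$$\Xi=\xi_\lambda^*\circ\exp(z_1\theta_1+\dots+z_n\theta_n):\ \mathcal O_{W,w}\to L[[t,z]],$$
and put $\varphi=\Xi(y)$.

Then $\Xi(\mathcal P_j)=P_j^\lambda(\varphi)$ and $\Xi(\mathfrak b_j)\subset(t^{m_j'})$. So $t^{m_j'}$ divides $P^\lambda_j(\varphi)$ and every monomial of degree $D$ in $\varphi$. It therefore divides $F_j^\lambda(\varphi)$. Moreover, $\varphi(t,0)=y^\lambda$, and
$$\det(\partial\varphi/\partial z)|_{z=0}=\xi_\lambda^*\det(\theta_iy_h)$$
has order $\kappa(a')$. By Lemma 2.1(a),
$$\dim_{y^\lambda}Z_{l'}(F^\lambda,m')\ge nl'-\kappa(a')\qquad(\lambda\neq0).$$

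The sets $Z_{l'}(F^\lambda,m')$ are the fibres of a closed subset of $\mathbb A^1\times J_{l'}$, and $\lambda\mapsto y^\lambda$ is a section. Local fibre dimension is upper semicontinuous on the source, by Chevalley's theorem. So the inequality also holds at $\lambda=0$. Together with (3.1), this proves (2). ∎

**Theorem 3.2.** *Fix $n,r,I$ and $R\ge0$. There is $M$ with the following property. Let $F$ be an $r$-tuple in $n$ variables, let $b\in I^r$, and let $\gamma\ge-R$. If the inequality*
$$c_F(m)-b\cdot m\le\gamma$$
*has a solution $m\in\mathbb N^r$, then it has a solution with $|m|\le M$.*

*Proof.* Suppose not. Then there are $F_i,b_i,\gamma_i$ and solutions $m_i$ such that $N_i=|m_i|$ is minimal among solutions and $N_i\to\infty$. We pass to subsequences freely. By the DCC, we may assume that $b_i$ is entrywise nondecreasing.

Lowering a positive entry of $m_i$ by one increases $c_{F_i}(m)-b_i\cdot m$ by at most $1$, and the result is not a solution. Hence
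$$(\min I)N_i-R-1\le c_{F_i}(m_i)\le N_i.\tag{3.2}$$

Apply Lemma 2.2 to $(F_i,m_i)$, obtaining $s_{i1}\le\dots\le s_{in}$. We may assume that each ratio $s_{ih}/N_i$ converges. Let $p$ be the number of zero limits. By (3.2), $p<n$. Thus
$$\sigma_i:=s_{i1}+\dots+s_{ip}=o(N_i),$$
and there is a fixed $D$ with $Ds_{i,p+1}\ge N_i$ for all large $i$.

Apply Proposition 3.1 to $F_i^{(p)}$. We may assume that the linear model $(\mu,\kappa)$ is independent of $i$. Let $a_i\in\mathbb Z_{>0}^q$ be the resulting vectors, and write
$$\omega_i(a)=\kappa(a)-b_i\cdot\mu(a)=\sum_h\omega_{ih}a_h.$$
Lemma 2.2(2) and Proposition 3.1(1) give $\sigma_i+\omega_i(a_i)\le\gamma_i$. Each sequence $(\omega_{ih})_i$ is bounded and nonincreasing.

We may assume that each ratio $a_{ih}/N_i$ converges in $[0,\infty]$. Let $T$ be the set of $h$ for which the limit is nonzero. Let $a_i''$ be obtained from $a_i$ by replacing the entries indexed by $T$ with $1$. Then $|a_i''|=o(N_i)$. We define $a_i'$ in two cases.

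- Suppose $\omega_{ih}\ge0$ for all $i$ and all $h\in T$. Put $a'_i=a_i''$. Then $\omega_i(a_i')\le\omega_i(a_i)$.
- Otherwise, there are $h\in T$ and $\delta>0$ with $\omega_{ih}\le-\delta$ for all large $i$. Obtain $a_i'$ from $a_i''$ by adding $\lceil(\sigma_i+|\omega_i(a_i'')|+R)/\delta\rceil$ to the $h$-th entry. Then $\sigma_i+\omega_i(a_i')\le-R$.

In both cases, $|a_i'|=o(N_i)$ and $\sigma_i+\omega_i(a_i')\le\gamma_i$.

Put $m_i'=\mu(a_i')$. Then $|m_i'|=o(N_i)$, so $\max m_i'\le a_{ih}$ for all $h\in T$ and all large $i$. Lemma 2.2(1) and Proposition 3.1(2) give
$$c_{F_i}(m_i')-b_i\cdot m_i'\le\sigma_i+\kappa(a_i')-b_i\cdot\mu(a_i')\le\gamma_i.$$
This contradicts the minimality of $N_i$. ∎

## 4. The ACC for semi-invariant power series

From now on we work over $\mathbb C$. A *datum of size $(n,r)$* consists of a lattice $N$ with $\mathbb Z^n\subset N\subset\mathbb Q^n$, and nonzero series
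$$f_j=\sum_uf_{ju}x^u\in\mathbb C[[x_1,\dots,x_n]]\qquad(1\le j\le r).$$
We require that, for each $e\in N$ and each $j$, the class $\langle u,e\rangle\bmod\mathbb Z$ is the same for all $u\in\operatorname{supp}f_j$. Put
$$\widetilde N=\{(e,m)\in N\times\mathbb Q^r: m_j\equiv\langle u,e\rangle\bmod\mathbb Z\text{ for all }j\text{ and }u\in\operatorname{supp}f_j\}.$$
This is a lattice containing $\mathbb Z^{n+r}$.

Call $v=(e,m)\in\widetilde N$ *positive* if all entries of $e$ are positive. For such $v$, write $t^ey=(t^{e_1}y_1,\dots,t^{e_n}y_n)$ and put
$$Z_f(v)=\{y\in\mathbb C[[t]]^n:\operatorname{ord}f_j(t^ey)\ge m_j\text{ for all }j\}.$$
We regard this as a closed subset of $J_l$ for large $l$, and write $c_f(v)$ for its codimension.

These are contact loci in the sense of §2. Indeed, let $\vartheta_j\in[0,1)$ be the fractional part of $m_j$, which depends only on $e$. Then
$$F_j=t^{-\vartheta_j}f_j(t^ey)\in\mathbb C[y][[t]],\qquad c_f(v)=c_F(m-\vartheta)\ \text{ if }m\ge0.\tag{4.1}$$

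For $b\in\mathbb R_{>0}^r$, define
$$\operatorname{wt}_b(v)=|e|+c_f(v)-b\cdot m,\qquad \alpha(N,f,b)=\inf_{v\text{ positive}}\operatorname{wt}_b(v).$$
Taking $e=(1,\dots,1)$ and $m=0$ shows that $\alpha\le n$.

Let $\rho$ be a common denominator of the $e_h$. The group $\mathbb C^*$ acts on $Z_f(v)$ by $y_h(t)\mapsto\zeta^{\rho e_h}y_h(\zeta^\rho t)$, and all weights are positive. Hence:

**(Cone)** Every irreducible component of $Z_f(v)$ contains $y=0$.

**Lemma 4.1.** *There is $M_0=M_0(n,r,I)$ such that, if $b\in I^r$ and $\alpha(N,f,b)\ge0$, then the infimum is attained at some $v\in(0,1]^n\times[0,M_0]^r$.*

*Proof.* Let $v=(e,m)$ be positive with finite weight. Write $e=e^0+e^1$, with $e^0\in(0,1]^n$ and $e^1\in\mathbb N^n$. Multiplication by $t^{e^1}$ embeds $Z_f(e,m)$ in $Z_f(e^0,m)$, so $c_f(e^0,m)\le|e^1|+c_f(e,m)$. Thus replacing $e$ by $e^0$ does not increase the weight. Neither does replacing a negative $m_j$ by $\vartheta_j$, since this leaves the locus unchanged.

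We may therefore assume $e\in(0,1]^n$ and $m=\vartheta+m'$ with $m'\in\mathbb N^r$. By (4.1),
$$0\le\operatorname{wt}_b(v)=|e|-b\cdot\vartheta+\big(c_F(m')-b\cdot m'\big).$$
The last bracket is at least $-n$. Theorem 3.2, with $R=n$, lets us bound $|m'|$ without increasing it. Only finitely many lattice points remain, so the infimum is attained. ∎

**Lemma 4.2 (degeneration).** *Let $v=(e,m)$ and $v'=(e',m')$ lie in $\widetilde N$. Let $M\ge\max m$ be a positive integer, and suppose that $v$ and $v+Mv'$ are positive. For $u\in\operatorname{supp}f_j$, define the integers*
$$L_j(u)=\langle u,e\rangle-m_j,\qquad L_j'(u)=\langle u,e'\rangle-m_j'.$$
*Assume that whenever $L'_j(u)<0$, both $L_j(u)$ and $L_j(u)+ML_j'(u)$ are nonnegative. Then $c_f(v+Mv')\le c_f(v)$.*

*Proof.* We may assume $Z_f(v)\neq\emptyset$. For $\lambda\in\mathbb C$, let $Z_\lambda\subset J_l$ be defined by the conditions
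$$\sum_{u:\,L_j(u)<0}f_{ju}\,\lambda^{L_j'(u)}\,t^{L_j(u)}y^u\in\mathbb C[[t]]\qquad(1\le j\le r).$$
These sums are finite, and the exponents of $\lambda$ are nonnegative by hypothesis. So the $Z_\lambda$ form a closed family over $\mathbb A^1$.

We have $Z_1=Z_f(v)$. For $\lambda\ne0$, fix a logarithm of $\lambda$. The map $y_h\mapsto\lambda^{e_h'}y_h$ then identifies $Z_\lambda$ with $Z_1$. By (Cone), $\dim_0Z_\lambda=\dim Z_1$. Semicontinuity of local fibre dimension gives $\dim Z_0\ge\dim Z_1$.

It remains to see that $Z_0=Z_f(v+Mv')$. The latter is defined by the monomials with $L_j(u)+ML_j'(u)<0$. By hypothesis, this inequality excludes $L_j'(u)<0$. Since $L_j(u)\ge-M$, it also excludes $L_j'(u)\ge1$. So it holds exactly when $L_j'(u)=0$ and $L_j(u)<0$. These are the monomials defining $Z_0$, and they carry the same powers of $t$. ∎

The next lemma is standard (compare [La]).

**Lemma 4.3.** *Let $\Lambda_i\subset\mathbb Q^q$ be lattices containing $\mathbb Z^q$. After passing to a subsequence, there is a closed subgroup $H\subset\mathbb R^q$ containing every $\Lambda_i$, such that each point of $H$ is the limit of a sequence of points $v_i\in\Lambda_i$.*

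*Proof.* By a diagonal argument, we may assume that each $u\in\mathbb Z^q$ lies either in almost all of the dual lattices $\Lambda_i^\vee$ or in only finitely many. The elements of the first kind form a subgroup $\Sigma$. It is finitely generated, so after discarding finitely many terms it lies in every $\Lambda_i^\vee$. Put
$$H=\{v\in\mathbb R^q:\langle u,v\rangle\in\mathbb Z\text{ for all }u\in\Sigma\}.$$
Then $H\supset\Lambda_i$. The Haar probability measures on $\Lambda_i/\mathbb Z^q$ and $H/\mathbb Z^q$ have as Fourier transforms the indicator functions of $\Lambda_i^\vee$ and $\Sigma$. So the former measures converge weakly to the latter. Hence every open set meeting $H$ meets $\Lambda_i$ for all large $i$. ∎

**Theorem 4.4.** *Fix $n$ and $r$. The nonnegative values of $\alpha(N,f,b)$, for all data of size $(n,r)$ and all $b\in I^r$, satisfy the ACC.*

*Proof.* Suppose that $\alpha_i=\alpha(N_i,f_i,b_i)\ge0$ increases strictly, with limit $\alpha$. Choose minimizers $v_i=(e_i,m_i)$ as in Lemma 4.1. The integers $c_{f_i}(v_i)$ are then bounded. Passing to a subsequence, we may assume that:

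- $b_i$ is nondecreasing, with limit $b$;
- $v_i$ converges to some $v_\infty=(e_\infty,m_\infty)$;
- $c_{f_i}(v_i)=c$ is constant;
- the lattices $\widetilde N_i$ satisfy Lemma 4.3, with group $H$.

Put $\chi(e,m)=|e|-b\cdot m$. Then $\alpha=c+\chi(v_\infty)$. Since $m_i\ge0$ and $b\ge b_i$, we have $c+\chi(v_i)\le\alpha_i<\alpha$. So $\chi(v_i-v_\infty)<0$ for every $i$.

Let $J=\{h:e_{\infty,h}=0\}$. Choose $\delta\in(0,1]$ with $e_{\infty,h}\ge2\delta$ for all $h\notin J$, and choose an integer $M\ge M_0+1$. Fix $i_0$ so large that $v'=v_{i_0}-v_\infty$ has sup norm less than $\delta/(4M)$. Then $v'\in H$, $\chi(v')<0$, and the entries of $v'$ indexed by $J$ are strictly positive.

Choose $v_i'=(e_i',m_i')\in\widetilde N_i$ converging to $v'$. For large $i$, we have:

- $\|v_i'\|_\infty<\delta/(4M)$;
- $e'_{ih}>0$ for $h\in J$;
- $e_{ih}\ge\delta$ and $e_{ih}+Me_{ih}'\ge\delta$ for $h\notin J$.

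In particular, $v_i+Mv_i'$ is positive. We check the remaining hypothesis of Lemma 4.2 for $v_i$ and $v_i'$. Let $u\in\operatorname{supp}f_{ij}$.

If $\sum_{h\notin J}u_h\ge M/\delta$, then $\langle u,e_i\rangle$ and $\langle u,e_i+Me_i'\rangle$ are both at least $M$. Since $m_{ij}$ and $m_{ij}+Mm_{ij}'$ are at most $M$, both $L_j(u)$ and $L_j(u)+ML_j'(u)$ are nonnegative.

Otherwise,
$$L_j'(u)\ge-\Big(\frac M\delta+1\Big)\frac{\delta}{4M}>-1.$$
As $L_j'(u)$ is an integer, it is nonnegative.

Lemma 4.2 now gives $c_{f_i}(v_i+Mv_i')\le c$. Therefore
$$\alpha=\lim\alpha_i\le\limsup\operatorname{wt}_{b_i}(v_i+Mv_i')\le c+\chi(v_\infty)+M\chi(v')<\alpha,$$
a contradiction. ∎

## 5. Minimal log discrepancies of hyperquotients

We now identify $\alpha$ with an mld. For actions that are free in codimension one, formulas of this kind and the corresponding inversion of adjunction are due to Nakamura and Shibata [NS1, NS3]. We need to allow ramification divisors, so we give a direct proof.

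### 5.1. Quotients of smooth varieties

Let a finite abelian group $\Gamma$ of order $\rho$ act faithfully on a smooth affine variety $A$ of dimension $n$, fixing a closed point $o$. We shrink $A$ equivariantly around $o$ when needed. Choose semi-invariant local coordinates $x_1,\dots,x_n$ at $o$. They embed $\Gamma$ in $(\mathbb C^*)^n$. Put
$$N=\{e\in\mathbb Q^n:\exp(2\pi\sqrt{-1}\,e)\in\Gamma\}.$$
This lattice is dual to the lattice of invariant Laurent monomials. Nonzero semi-invariant regular functions $f_1,\dots,f_r$ give a datum $(N,f)$.

Let $V=A/\Gamma$, and let $\bar o$ be the image of $o$. For $b\in\mathbb R_{>0}^r$, define $\Theta$ by requiring that $K_V+\Theta$ pull back to $K_A+\sum b_j\operatorname{div}f_j$.

Take a log resolution $\psi:W\to V$ with an snc divisor $E=\sum E_i$. We require that $E$ contain the exceptional locus and the zero locus of $(x_1\cdots x_nf_1\cdots f_r)^\rho$, and that $\psi^{-1}(\bar o)$ be a union of components of $E$.

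For a semi-invariant function $g$, put $\operatorname{ord}_{E_i}g=\rho^{-1}\operatorname{ord}_{E_i}(g^\rho)$. The invariant form
$$\omega=\frac{dx_1\wedge\dots\wedge dx_n}{x_1\cdots x_n}$$
descends to a rational form on $W$ with no zeros or poles outside $E$. Put
$$\kappa_i=1+\operatorname{ord}_{E_i}\omega+\operatorname{ord}_{E_i}(x_1\cdots x_n),\qquad\mu_{ji}=\operatorname{ord}_{E_i}f_j.$$
Computing canonical divisors with $\omega$ gives
$$a(E_i,V,\Theta)=\kappa_i-\sum_jb_j\mu_{ji}.\tag{5.1}$$

**Lemma 5.1.**

(a) *If $\psi(E_i)=\bar o$, then $\alpha(N,f,b)\le a(E_i,V,\Theta)$.*

(b) *Let $v=(e,m)$ be positive, with $c_f(v)<\infty$. There are a point $w\in\psi^{-1}(\bar o)$ and integers $a_i\ge0$, positive exactly when $w\in E_i$, such that*
$$\sum_ia_i\mu_{ji}\ge m_j\ \text{ for all }j,\qquad\sum_ia_i\,a(E_i,V,\Theta)\le\operatorname{wt}_b(v).$$

*Proof.* (a) Put $e_h=\operatorname{ord}_{E_i}x_h>0$ and $m_j=\mu_{ji}$. Invariant rational functions have integral order along $E_i$. Applying this to the invariant Laurent monomials and to $f_j/x^u$, for $u\in\operatorname{supp}f_j$, shows that $(e,m)\in\widetilde N$.

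Take local coordinates $u_1,\dots,u_n$ at a general closed point of $E_i$, with $E_i=\{u_1=0\}$. Embed the local ring in $\mathbb C[[t,z]]$ by
$$u_1\mapsto t(1+z_1),\qquad u_h\mapsto z_h\quad(h\ge2).$$
Then $x_h^\rho$ maps to $t^{\rho e_h}$ times a unit. We have $\mathbb C(A)=\mathbb C(V)(x_1,\dots,x_n)$, so the embedding extends to $\mathbb C(A)$, with $x_h\mapsto t^{e_h}\varphi_h$ for units $\varphi_h\in\mathbb C[[t,z]]$.

By integrality, this gives a local homomorphism $\mathcal O_{A,o}\to\mathbb C[[t^{1/\rho},z]]$. It sends $f_j$ to $f_j(t^e\varphi)$, which is therefore $t^{m_j}$ times a unit.

Now pull back $\omega$, treating $t$ as a constant. In the coordinates $u$, the coefficient of $dz_1\wedge\dots\wedge dz_n$ is a unit times $t^{1+\operatorname{ord}_{E_i}\omega}=t^{\kappa_i-|e|}$. In the coordinates $x$, it is a unit times $\det(\partial\varphi/\partial z)$. Lemma 2.1(a) and (4.1) give $c_f(e,m)\le\kappa_i-|e|$. Conclude by (5.1).

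(b) Apply Lemma 2.1(b) to a component of $Z_f(v)$ of maximal dimension. The substitution $x=t^ey$ defines a local homomorphism $\mathcal O_{A,o}\to L[[t^{1/\rho}]]$, and
$$\operatorname{ord}\det(\partial_ix_h)\le|e|+c_f(v).$$
The determinant is nonzero, so the images of the $x_h$ are algebraically independent and the homomorphism is injective. It sends invariants into $L[[t]]$. We obtain a dominant arc in $V$ through $\bar o$, which lifts to an arc $\xi$ in $W$.

Let $w=\xi(0)$, and let $a_i$ be the order of $\xi$ along $E_i$. Then $\sum_i a_i\mu_{ji}=\operatorname{ord}f_j(t^ey)\ge m_j$. By (Log),
$$\operatorname{ord}\frac{\det(\partial_ix_h)}{x_1\cdots x_n}=\operatorname{ord}\omega(\partial_1,\dots,\partial_n)\ge\sum_ia_i(1+\operatorname{ord}_{E_i}\omega).$$
Hence $\sum a_i\kappa_i\le|e|+c_f(v)$. Conclude by (5.1). ∎

### 5.2. Complete intersections

**Proposition 5.2.** *Let $(X,B)$ be an $I$-hyperquotient pair of dimension $d$, defined by $(Y,\sum b_jD_j)$ and an abelian group $\Gamma$. Suppose that $\Gamma$ fixes a closed point $o\in Y$ lying on every $D_j$, and let $\bar o\in X$ be its image. Then there are an integer $\nu\ge0$ with $\nu+\sum b_j\le d$, and a datum $(N,f)$ in $n=d+\nu$ variables, such that*
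$$\operatorname{mld}_{\bar o}(X,B_s)=\alpha(N,f,b(s))\qquad(0\le s<1).$$
*Here $b(s)$ consists of $\nu$ entries equal to $1$, followed by the entries $(1-s)b_j$.*

*Proof.* **The embedding.** Near $o$, embed $Y$ equivariantly in a representation of $\Gamma$. Cut the ambient space by semi-invariant equations of $Y$ whose differentials form a basis of the conormal space of $T_oY$. This gives a smooth $\Gamma$-variety $A\supset Y$ with $T_oA=T_oY$. Write $\dim A=n=d+\nu$.

By complete reducibility, $Y$ is defined near $o$ by a regular sequence of semi-invariants $h_1,\dots,h_\nu\in\mathfrak m_o^2$. Likewise, $D_j$ is cut out on $Y$ by a semi-invariant function $g_j$ on $A$. Apply §5.1 to $f=(h_1,\dots,h_\nu,g_1,g_2,\dots)$, and write $\Theta_s$ for the divisor corresponding to $b(s)$.

The varieties $\{h_1=\dots=h_i=0\}$ are normal near $o$, because $Y$ is. We can therefore apply inversion of adjunction for log canonicity [K07] successively. It shows that
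$$\Big(A,\ \sum\operatorname{div}h_i+\sum b_j\operatorname{div}g_j\Big)$$
is lc near $o$. Blowing up $o$ gives $n-2\nu-\sum b_j\ge0$, which is the stated bound.

**The inequality $\alpha\le\operatorname{mld}$.** No $x_h$ vanishes identically on $Y$. So $A\to V$ is étale at the generic point of $Y$, and the $h_i$ are regular parameters there. We may thus choose $\psi$ to be an isomorphism over the generic point of $X\subset V$.

Number the components of $E$ so that $E_1,\dots,E_\nu$ pass through that point and correspond to $h_1,\dots,h_\nu$. They have log discrepancy zero. The strict transform $X_W$ of $X$ is a component of their intersection. (If $\nu=0$, then $X_W=W$.) After shrinking $V$, the image of every stratum of $E$ contains $\bar o$.

The residue of $dx_1\wedge\dots\wedge dx_n/(h_1\cdots h_\nu)$ generates $\omega_Y$. Taking the residue of its $\rho$-th power along $X_W$ shows that, for $i>\nu$, each component of $E_i\cap X_W$ has log discrepancy $a(E_i,V,\Theta_s)$ for $(X,B_s)$. The morphism $X_W\to X$ is a log resolution whose fibre over $\bar o$ is a divisor. Hence
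$$\operatorname{mld}_{\bar o}(X,B_s)=\min\{a(E_i,V,\Theta_s):\psi(E_i)=\bar o,\ E_i\cap X_W\ne\emptyset\}.\tag{5.2}$$
Lemma 5.1(a) now gives $\alpha(N,f,b(s))\le\operatorname{mld}_{\bar o}(X,B_s)$.

**The reverse inequality.** Fix a positive $v$ with $c_f(v)<\infty$. We must show that $\operatorname{mld}_{\bar o}(X,B_s)\le\operatorname{wt}_{b(s)}(v)$. Both sides are continuous in $s$, so we may assume $s>0$. Then $(Y,(1-s)\Delta)$ is klt.

Let $g$ be a regular function on $V$ that does not vanish identically on $X$. For small $\varepsilon>0$, the pair $(Y,(1-s)\Delta+\varepsilon\operatorname{div}g)$ is lc. By inversion of adjunction on $A$, the pair $(V,\Theta_s+\varepsilon\operatorname{div}g)$ is lc near $\bar o$. Thus every lc centre of $(V,\Theta_s)$ through $\bar o$ contains $X$. Since $\psi$ is an isomorphism over the generic point of $X$, it follows that
$$a(E_i,V,\Theta_s)>0\ \text{ for }i>\nu,\qquad E_1\cap\dots\cap E_\nu=X_W.\tag{5.3}$$

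For an integer $P>0$, let $v_P$ be obtained from $v$ by adding $P$ to the $\nu$ entries of $m$ belonging to $h_1,\dots,h_\nu$. The locus $Z_f(v_P)$ is cut out in $Z_f(v)$ by at most $\nu P$ equations, all vanishing at $y=0$. By (Cone) and Krull's theorem, $c_f(v_P)\le c_f(v)+\nu P$. Hence
$$\operatorname{wt}_{b(s)}(v_P)\le\operatorname{wt}_{b(s)}(v).$$

Apply Lemma 5.1(b) to $v_P$. By (5.3), the resulting integers $a_i$ with $i>\nu$ are bounded independently of $P$. For $j\le\nu$, we have
$$a_j+\sum_{i>\nu}a_i\mu_{ji}\ge m_j+P.$$
So for large $P$, all of $a_1,\dots,a_\nu$ are positive, and hence $w\in X_W$. Some $E_i$ through $w$ maps to $\bar o$. For this $i$, (5.2) gives
$$\operatorname{mld}_{\bar o}(X,B_s)\le a(E_i,V,\Theta_s)\le\operatorname{wt}_{b(s)}(v).\qquad∎$$

## 6. Proofs of the main results

### Proof of Theorem B

First let $\eta$ be a closed point. Let $E$ compute $\operatorname{mld}_\eta(X,B)$, and let $E_Y$ be a divisor over $Y$ lying above $E$. Its centre is a closed point $o$. Its inertia group $\Gamma\subset G$ is cyclic and fixes $o$.

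Let $(X',B_s')$ be the quotient of $(Y,(1-s)\Delta)$ by $\Gamma$. The finite morphism $(X',B_s')\to(X,B_s)$ is crepant, so it multiplies log discrepancies by ramification indices [KM, proof of Proposition 5.20]. Therefore
$$\operatorname{mld}_\eta(X,B_s)\le\operatorname{mld}_{\bar o}(X',B_s').$$
Equality holds for $s=0$, because the divisor over $X'$ induced by $E_Y$ is unramified over $E$.

Discard the $D_j$ that do not contain $o$, and apply Proposition 5.2. We obtain a datum with $n\le2d$ and $r\le d/\min I$ such that
$$\operatorname{mld}_\eta(X,B)=\alpha(N,f,b(0)),\qquad\operatorname{mld}_\eta(X,B_s)\le\alpha(N,f,b(s)).$$
Theorem 4.4 gives (1) for closed points. Evaluating $\operatorname{wt}_{b(s)}$ at the minimizer for $b(0)$ from Lemma 4.1 gives a constant $M'=M'(d,I)$ such that
$$\operatorname{mld}_\eta(X,B)\le2d,\qquad\operatorname{mld}_\eta(X,B_s)\le\operatorname{mld}_\eta(X,B)+sM'\quad(0\le s<1).\tag{6.1}$$

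Now let $\eta$ be arbitrary. The mld at a general closed point of $\overline{\{\eta\}}$ equals the mld at $\eta$ plus $\dim\overline{\{\eta\}}$ [Am1, Proposition 2.3]. This gives (1). Applied to both $B$ and $B_s$, it also gives (6.1).

For (2), fix a log resolution on which all the numbers $\operatorname{mld}_\eta(X,B_s)$ are computed. For sufficiently small $s>0$, a divisor $E$ on it that computes $\operatorname{mld}_\eta(X,B_s)$ also computes $\operatorname{mld}_\eta(X,B)$. Since
$$a(E,X,B_s)=(1-s)\,a(E,X,B)+s\,a(E,X,B_1),$$
the inequalities (6.1) give $a(E,X,B_1)\le2d+M'$. ∎

### Proof of Theorem A

Let $E$ compute $\operatorname{mld}_\eta(X,B)$. We construct a crepant $I$-hyperquotient model near the centre of $E$.

**Step 1: a $\mathbb Q$-factorial klt model.** Let $X'\to X$ be a $\mathbb Q$-factorial dlt modification of $(X,B)$ [Fu, Theorem 10.4]. If $K_X$ is $\mathbb Q$-Cartier, take instead a $\mathbb Q$-factorial dlt modification of $(X,0)$.

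In both cases $X'$ is klt. The crepant boundary $B'=\sum b_jB_j'$ is the strict transform of $B$ plus the reduced exceptional divisor, so $b_j\in I$. In the second case we also have
$$a(\,\cdot\,,X,0)\le a(\,\cdot\,,X',0).\tag{6.2}$$

**Step 2: an abelian cover.** Shrink $X'$ around the generic point of the centre of $E$. We may then write $\rho K_{X'}=\operatorname{div}g_0$ and $\rho B_j'=\operatorname{div}g_j$ for some positive integer $\rho$. Let $\widetilde X$ be the normalization of $X'$ in the field obtained by adjoining $\rho$-th roots of $g_0,g_1,\dots$.

The cover $\widetilde X\to X'$ is Galois, with group $G$ say, and is étale in codimension one. The divisor $K_{\widetilde X}$ and the pullbacks of the $B_j'$ are Cartier. Since $\widetilde X$ is klt and $K_{\widetilde X}$ is Cartier, $\widetilde X$ is canonical.

**Step 3: a terminal model.** Only finitely many exceptional divisors over $\widetilde X$ have log discrepancy $1$ [KM, Proposition 2.36], and $G$ permutes them. They induce exceptional divisors over $X'$ of log discrepancy at most $1$ for $(X',0)$. By [BCHM, Corollary 1.4.3], there is a projective birational morphism $X''\to X'$ extracting exactly these divisors.

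Let $Y$ be the normalization of $X''$ in $\mathbb C(\widetilde X)$. Then $X''=Y/G$, and $Y\to\widetilde X$ extracts exactly the exceptional divisors of log discrepancy $1$. So $Y\to\widetilde X$ is crepant, $K_Y$ is Cartier, and $Y$ is terminal. By Reid's theorem [KM, Corollary 5.38], such a threefold has only isolated cDV singularities. In particular, $Y$ is lci. This is the only step that uses dimension three.

**Step 4: conclusion.** The pullbacks $D_j$ of the $B_j'$ to $Y$ are $G$-invariant effective Cartier divisors, and $K_Y+\sum b_jD_j$ is the pullback of $K_{X'}+B'$. The quotient $(X'',B'')$ is therefore an $I$-hyperquotient pair, crepant over $(X,B)$.

Let $\eta''$ be the generic point of the centre of $E$ on $X''$. Every divisor centred at $\eta''$ is centred at $\eta$ on $X$. Hence
$$\operatorname{mld}_\eta(X,B)=\operatorname{mld}_{\eta''}(X'',B''),$$
and every divisor computing the right side also computes the left side. Theorem B(1) gives (1).

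Finally, the sum of $K_{X''}$ and the branch divisor is the pullback of $K_{X'}$. So Theorem B(2) and (6.2) give (2). ∎

### Proof of Corollary C

By [K21, Theorem 4.6], restated in [K23, §2], all the assertions are equivalent on a fixed klt germ. It therefore suffices to prove the ACC for $\operatorname{mld}_x(X,\mathfrak a)$ with exponents in a DCC set.

We may assume that $(X,\mathfrak a)$ is lc and that each $\mathfrak a_j\subset\mathfrak m$. Fix an integer $q\ge\operatorname{lct}_x(\mathfrak m)$, so that $r_j\le q$ for all $j$. Choose general elements $g_{j1},\dots,g_{jq}\in\mathfrak a_j$, and put
$$B=\sum_{j,i}\frac{r_j}{q}\operatorname{div}g_{ji}.$$
Bertini's theorem on a log resolution of $\mathfrak m\prod\mathfrak a_j$ shows that $(X,B)$ is lc near $x$ and that $\operatorname{mld}_x(X,B)=\operatorname{mld}_x(X,\mathfrak a)$. The coefficients $r_j/q$ lie in a fixed DCC subset of $(0,1]$, so Theorem B(1) applies. ∎
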